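\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Warning}{Warning}[section]
\theoremstyle{remark}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\bbR}{\mathbb R}\newcommand{\bbP}{\mathbb P}\newcommand{\bbE}{\mathbb E}
\newcommand{\bbA}{\mathbb A}\newcommand{\bbD}{\mathbb D}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\varepsilon}\newcommand{\lr}{\leftrightarrow}\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\dd}{\mathsf d}\newcommand{\yy}{\mathbf y}

\title[Mott's law in two dimensions]{Mott's law in two dimensions: the pre-exponential factor of the Miller--Abrahams resistor network}
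\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Miller--Abrahams resistor network on a planar Poisson point process, with i.i.d.\ energy marks of density proportional to $|E|^\alpha$. At low temperature its conductivity was known only on the logarithmic scale. We prove that it lies between two constant multiples of the critical conductance $\exp\{-\chi\beta^{(\alpha+1)/(\alpha+3)}\}$, the constants depending only on $\alpha$. Hence in two dimensions the pre-exponential factor in Mott's law is of order one, as predicted in the physics literature. The underlying percolation model is neither planar nor self-dual. The main step is to extend to it Kesten's near-critical scaling theory.
\end{abstract}

\maketitle

\section{Introduction}

At low temperature the electrons of a lightly doped semiconductor are localized at the impurities, and they carry current by phonon-assisted hops. Miller and Abrahams \cite{MA} reduced the computation of the conductivity to that of a random resistor network. Its nodes are the impurity positions $x_i\in\bbR^d$, each with an energy $E_i$, and any two nodes are joined by a filament of conductance
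\begin{equation}\label{cond}
c_{i,j}=\exp\Big\{-\frac2\gamma|x_i-x_j|-\frac\beta2\big(|E_i|+|E_j|+|E_i-E_j|\big)\Big\}.
\end{equation}
Here $\gamma$ is the localization length and $\beta$ the inverse temperature. For a density of states proportional to $|E|^\alpha$, Mott's law \cite{M,SE} reads
\begin{equation}\label{mott}
\sigma(\beta)=A(\beta)\exp\big\{-\chi\,\beta^{\frac{\alpha+1}{\alpha+1+d}}\big\}.
\end{equation}

The critical path analysis of \cite{AHL} identifies the exponential in \eqref{mott} with the \emph{critical conductance}, the supremum of those $c$ for which the filaments of conductance at least $c$ percolate. It does not determine the pre-exponential factor $A(\beta)$, which depends on the geometry of percolation near the threshold. In the heuristic picture of \cite[Chapter 5]{SE} and \cite{LD,TH}, the current follows a network whose links have roughly the critical conductance and whose mesh $L$ is a percolation correlation length. This gives $A\approx L^{2-d}$. In the plane the length should therefore drop out, and $A$ should be of order one.

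The rigorous results concern the exponential factor. Bounds with the correct power of $\beta$ were proved for Mott's random walk in \cite{FSS,FM}. In \cite{F1} Faggionato showed that the conductivity of a large box converges to a constant $\sigma(\beta)$ proportional to the diffusion coefficient of that walk. For Poisson impurities she then identified $\chi$ in \cite{F2}, through the estimates on left-right crossings provided by \cite{FMi,FH}. These results give $\log A(\beta)=o(\beta^{(\alpha+1)/(\alpha+1+d)})$, which leaves room even for a stretched exponential prefactor.

In this work we prove that, for $d=2$ and Poisson impurities,
\[
C^{-1}\le A(\beta)\le C\qquad\text{for all large }\beta
\]
(cf.~Theorem \ref{teo1}). To our knowledge this is the first rigorous determination of the order of the conductivity of \eqref{cond} in dimension $d\ge2$. For self-dual media the analogous statement follows from Dykhne's formula \cite{Dy}, but the Miller--Abrahams network has no duality.

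Changing the critical conductance by a bounded factor moves the percolation parameter by an amount that vanishes as $\beta\to\infty$. One must therefore compare the two sides of the threshold, and count the bottlenecks in a correlation box up to constants. For planar lattices this is done by Kesten's theory \cite{K,N}, which rests on dual paths and lowest crossings. These tools are missing here, since two filaments can cross without being connected. We prove Kesten's scaling relation, and the equivalence of the subcritical and supercritical correlation lengths, without planarity (cf.~Theorem \ref{teo2}).

Several ideas come from earlier work. Gluing paths by a surgery whose location can be recovered is due to Duminil-Copin, Sidoravicius and Tassion \cite{DST} and to Newman, Tassion and Wu \cite{NTW}, who treated slabs (see also \cite{BS}). Section \ref{sec_glue} is a continuum version of their method, and Proposition \ref{rsw} follows the reflection argument of \cite{NTW}, shortened by isotropy. The renormalization in Proposition \ref{finite} uses a stopping rule of Kozma and Nitzan \cite{KN} and a successive search for crossings as in \cite{T,FMi}. The recursion in the proof of arm separation is Kesten's. Arm events at two different levels, and their use for optimal paths, appear for planar lattices in \cite{DSV,DLW}.

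We do not prove that $A(\beta)$ converges, and we do not treat $d\ge3$, where $A(\beta)$ should involve a critical exponent. For the related problem of near-critical diffusivity in high-dimensional Bernoulli percolation see \cite{GHL}.

\medskip
\noindent{\bf Outline of the paper}. Section \ref{sec_main} contains the model and the results, and Section \ref{sec_prel} some standard tools. In Sections \ref{sec_glue} and \ref{sec_cross} we glue paths and estimate crossing probabilities. Section \ref{sec_two} deals with two-cluster events. Theorems \ref{teo2} and \ref{teo1} are proved in Sections \ref{sec_near} and \ref{sec_proof}, respectively.

\section{Model and main results}\label{sec_main}

Fix $\alpha\ge0$. Let $\{x_i\}$ be a Poisson point process on $\bbR^2$ with intensity $\lambda$. Let the marks $E_i$ be i.i.d.\ with density proportional to $|E|^\alpha$ on $[-E_*,E_*]$. The density of states is then $g_0|E|^\alpha$, where $g_0:=\lambda(\alpha+1)/(2E_*^{\alpha+1})$.

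\begin{Definition}[Conductivity]
Let $\Lambda_\ell:=(-\ell/2,\ell/2)^2$. Consider the nodes in the stripe $\bbR\times(-\ell/2,\ell/2)$ and the filaments \eqref{cond} between them having at least one end in $\Lambda_\ell$. We denote by $\sigma_\ell$ the minimum of $\sum_{\{i,j\}}c_{i,j}(U_i-U_j)^2$ over the potentials $U$ equal to $0$ on the left of $\Lambda_\ell$ and to $1$ on its right.
\end{Definition}

By \cite[Corollary 2.7 and Section 3.3]{F1}, $\sigma_\ell$ converges a.s.\ as $\ell\to\infty$ to a nonrandom limit $\sigma(\beta)$. This limit equals $\lambda D_{1,1}$, where $D$ is the effective homogenized matrix.

\begin{Definition}[The graphs $G_r$]
Let $\xi$ be a Poisson point process on $\bbR^2\times\bbR$ with intensity measure $\mu=dx\,|E|^\alpha dE$. The \emph{label} of two points $v=(x_v,E_v)$ and $w=(x_w,E_w)$ is
\[
\dd(v,w):=|x_v-x_w|+\tfrac12\big(|E_v|+|E_w|+|E_v-E_w|\big).
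\]
The graph $G_r$ at \emph{level} $r$ has vertex set $\xi$, and its edges are the pairs with label at most $r$. We write $r_c$ for the infimum of the levels at which an infinite component exists with positive probability.
\end{Definition}

The number $r_c$ depends only on $\alpha$, and comparison with the Gilbert disc graph gives $0<r_c<\infty$. We set
\[
\zeta:=\Big(\frac{4\beta^{\alpha+1}}{g_0\gamma^2}\Big)^{\frac1{\alpha+3}}.
\]
If lengths are measured in units of $\gamma\zeta/2$ and energies in units of $\zeta/\beta$, the nodes become the points of $\xi$ with $|E|\le E_*\beta/\zeta$, and the conductances become $e^{-\zeta\dd(v,w)}$. This change of units does not affect $\sigma(\beta)$. For large $\beta$ the critical conductance is thus $e^{-r_c\zeta}$.

\begin{Theorem}\label{teo1}
There is $C<\infty$, depending only on $\alpha$, such that
\[
C^{-1}e^{-r_c\zeta}\le\sigma(\beta)\le C\,e^{-r_c\zeta}
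\]
whenever $r_c\zeta\ge2$ and $E_*\beta\ge2r_c\zeta$, and in particular for all large $\beta$.
\end{Theorem}

For $\alpha=0$ this reads $\sigma\asymp\exp\{-(T_0/T)^{1/3}\}$ with $k_BT_0=4r_c^3/(g_0\gamma^2)$. For $\alpha=1$ one gets the Efros--Shklovskii exponent $1/2$, again with a prefactor of order one.

To state the percolation result we fix some language. We write $\bbD(x,n)$ for the disc of center $x$ and radius $n$, and $\bbA(m,n):=\{m\le|x|\le n\}$. A vertex lies in $U\subset\bbR^2$ if its position does. Distances and diameters refer to positions. A \emph{cluster} of $U$ is a component of the graph induced on $U$. By a \emph{side} of a rectangle or of an annulus we mean the inner layer of width $2r_c$ along that side. A \emph{crossing} is a path in the set which joins opposite sides. We put
\begin{align*}
\phi_r(n)&:=\bbP\big(G_r\text{ has a crossing of }\bbA(n,2n)\big),\\
\pi_r(m,n)&:=\bbP\big(\text{two distinct $G_r$-clusters of $\bbA(m,n)$ cross it}\big).
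\end{align*}
By convention the last event is sure when $n<2m$. It plays the role of the four-arm event. Given $\delta>0$, $n_0$ and an interval $I$, we set
\begin{equation}\label{defL}
L(I):=\sup\{N:\ \delta\le\phi_r(n)\le1-\delta\ \text{ for all }r\in I,\ n_0\le n<N\}.
\end{equation}
The two correlation lengths are $L_-(\e):=L([r_c-\e,r_c])$ and $L_+(\e):=L([r_c,r_c+\e])$.

\begin{Theorem}\label{teo2}
There are $\delta>0$ and $n_0,n_1<\infty$ such that $L(\{r_c\})=\infty$ and, uniformly in $0<\e\le r_c/2$,
\[
L_-(\e)\asymp L_+(\e)\asymp L_\pm(\e/2),\qquad \e\,L_\pm(\e)^2\,\pi_{r_c}\big(n_1,L_\pm(\e)\big)\asymp1 .
\]
\end{Theorem}

\begin{Warning}
Positive constants $c,C$, and those implicit in $\asymp$, depend only on $\alpha$ and on the parameters displayed with them. Until Section \ref{sec_proof} all levels belong to $I_0:=[r_c/2,2r_c]$. Hence edges have length at most $2r_c$, and we discard the points with $|E|>2r_c$, which are isolated. We set $R:=100r_c$ and $n_0:=10^5R$, and we write $U^+$ for the $R$-neighborhood of $U\subset\bbR^2$.
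\end{Warning}

\section{Preliminary facts}\label{sec_prel}

Paths are self-avoiding. When we speak of intersections in the plane, we identify a path with its polygonal line. We write $f_r(a,b)$ for the probability of a horizontal crossing of $[0,a]\times[0,b]$. The law of $G_r$ is invariant under all isometries of the plane.

We use the Harris--FKG inequality and the multivariate Mecke formula (cf.~\cite{LP}). The latter has the following standard consequences, for $U$ bounded and $\Phi\ge0$. First,
\begin{equation}\label{delete}
\bbE\sum_{\Delta\subset\xi\cap U}\Phi(\xi\setminus\Delta)=e^{\mu(U)}\,\bbE\,\Phi(\xi),
\end{equation}
where $\mu(U)$ stands for $\mu(U\times[-2r_c,2r_c])$. Second, given the clusters of $U$ meeting a fixed set, the other points of $U$ form a Poisson process with intensity $\mu$ on a subset. Third, if $\Phi$ is increasing in its second argument and $\tilde\xi$ is an independent copy of $\xi$, then
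\begin{equation}\label{others}
\bbE\sum_{K\text{ cluster of }U}\Phi(K,\xi\setminus K)\le\bbE\sum_{K\text{ cluster of }U}\Phi(K,\tilde\xi).
\end{equation}
By scaling, the mean number per unit area of pairs with label at most $s$ is a constant times $s^{4+2\alpha}$. In particular, pairs with label in an interval $J\subset I_0$ have density at most $C|J|$.

We use the BK inequality \cite{vdB} in this form: if $Y$ is the maximal number of vertex-disjoint paths from a given family in a bounded set, then $\bbP(Y\ge j)\le\bbP(Y\ge1)^j$.

Finally, for two probabilities we write $p\succeq p'$ if $p\ge h(p')$ for a nondecreasing function $h$, independent of the level and of the scale, which is positive on $(0,1]$ and tends to $1$ at $1$. This relation is transitive. For a bounded number of increasing events, Harris' inequality gives the square-root trick $\max_i\bbP(\cE_i)\succeq\bbP(\bigcup_i\cE_i)$.

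\section{Gluing of paths}\label{sec_glue}

Let $A,B,X,V,Z,D$ be bounded Borel subsets of $\bbR^2$ such that
\[
V\cup Z^+\subset D,\qquad Z^+\cap(A\cup X)=\emptyset .
\]
In this section $\xi$ is only required to be Poisson on a set $W\supset Z^+$. Outside $W$ it may be a fixed locally finite configuration. The constants depend on none of these data. We write $A\lr X$ if a path in $D$ joins $A$ to $X$, and $K$ for the union of the clusters of $D$ meeting $X$.

When $A$ is joined to $B$ in $V$, we select a \emph{random path} $\Gamma$ as follows. Add to the graph on $V$ a vertex $o$ adjacent to its vertices in $A$, and a vertex $o'$ adjacent to its vertices in $B$. Start at $o$. At each step move to a uniformly chosen \emph{allowed} neighbor, that is, one from which $o'$ can be reached without using the vertices already visited. Let $p_\xi(\tau)$ be the probability that $\Gamma$ begins with the path $\tau$.

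A \emph{contact} is a vertex of $\Gamma$ in $Z$ within distance $10r_c$ of $K$. Let $M$ be the maximal number of contacts at mutual distances larger than $R$, with $M=0$ if $\Gamma$ does not exist.

\begin{Lemma}\label{glue1}
It holds $\bbE[M;\,A\nlr X]\le C\,\bbP(A\lr X)$.
\end{Lemma}

\begin{proof}
\emph{Step 1: the surgery.} Suppose that $A\nlr X$. Fix a value of $\Gamma$ and a contact $a$. Choose $b\in K$ within $10r_c$ of $a$, and a path $\Gamma'$ in $D$ from $X$ to a neighbor of $b$, avoiding $b$.

Put $\hat v:=(x_v,E_v/40)$. The energy term in $\dd(v,w)$ is the diameter of $\{0,E_v,E_w\}$, so every neighbor of $v$ is a neighbor of $\hat v$. For $j=1,\dots,100$ sample independently a point with law proportional to $\mu$ on
\[
\bbD\big(x_b+\tfrac j{100}(x_a-x_b),\,r_c/20\big)\times[-r_c/20,r_c/20].
\]
Together with $\hat a$ and $\hat b$, these points form a connected set at any level in $I_0$. Moreover $\hat b$ is adjacent to $\Gamma'$, and $\hat a$ is adjacent to the predecessor of $a$ on $\Gamma$. In this set choose a shortest path $\yy=(y_1,\dots,y_k)$ from a neighbor of $\Gamma'$ to a neighbor of $\Gamma\setminus\{o,o'\}$, and write $y:=y_k$. Then $\yy$ has no chords, only $y_1$ is adjacent to $\Gamma'$, and only $y$ is adjacent to $\Gamma\setminus\{o,o'\}$. Stop $\Gamma'$ at its first vertex adjacent to $y_1$.

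Let $g$ be the first vertex of $\Gamma$ adjacent to $y$, and let $\tau$ be the part of $\Gamma$ from $o$ to $g$. If $y\notin V$, put $\Gamma^*:=\Gamma$. If $y\in V$, let $g'$ be the last vertex of $\Gamma$, possibly $o'$, adjacent to $y$ or to $g$, and let $\Gamma^*$ be $\Gamma$ without the vertices strictly between $g$ and $g'$.

We obtain $\xi'$ by deleting all points of $\bbD(x_a,20r_c)$ outside $\Gamma^*\cup\Gamma'$ and adding $\yy$. The point $b$ is always deleted. If $\hat a\in\yy$, then $\hat a=y\in V$ and $a$ is deleted too. So each point of $\yy$ is either a sampled point or a \emph{lowered} point $\hat v$ which replaces $v$.

\emph{Step 2: the random path in $\xi'$.} The disc above contains all neighbors of $\yy$ and of $g$. Hence the set $K':=(K\cap\xi')\cup\{y_1,\dots,y_{k-1}\}$ is joined to the rest of $\xi'\cap D$ by a single edge $\{y^-,y\}$. We claim that
\begin{equation}\label{quarter}
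\text{in $\xi'$, the random path begins with $\tau$ and avoids $K'$ with probability}\ \ge p_\xi(\tau)/4 .
\end{equation}
Consider a step taken from a vertex of $\tau$ other than $g$. A neighbor allowed in $\xi'$ has a continuation to $o'$. Either this continuation avoids $y$, and then it is a path of $\xi$, or just before $y$ it visits a vertex of $\Gamma$ not earlier than $g$. In both cases the neighbor is allowed in $\xi$. Since $\tau$ can be completed in $\xi'$, we get $p_{\xi'}(\tau)\ge p_\xi(\tau)$.

If $y\notin V$, the path cannot enter $K'$. Let $y\in V$. The neighbors of $g$ outside $\tau$ lie in $\{y,g'\}$, and those of $y$ lie in $\{g,g',y^-\}$. If $g'$ is adjacent to $y$, the path continues with $y,g'$ with probability at least $1/4$. Otherwise it continues with $g'$ with probability at least $1/2$. In either case $K'$ can no longer be reached. This proves \eqref{quarter}.

On the event in \eqref{quarter}, every shortest path in $D$ from $X$ to the random path runs through $\yy$ and ends at most one step later. Select one such shortest path by a fixed rule. For an arbitrary configuration $\xi'$ and tuple $\yy$, let $F(\xi',\yy)$ be the probability that the selected path exists and has the points of $\yy$ among its last $103$ vertices. Summing over tuples of distinct points,
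\begin{equation}\label{recover}
\sum_{\yy\subset\xi'}F(\xi',\yy)\le C\,\mathbf 1\{A\lr X\text{ in }\xi'\}.
\end{equation}
Fix $\xi,\xi',\yy$. Each $\tau$ compatible with them ends at its first vertex adjacent to $y$, so none is an initial part of another. By \eqref{quarter}, the sum of $p_\xi(\tau)$ over these $\tau$ is at most $4F(\xi',\yy)$.

\emph{Step 3: counting.} Perform the surgery separately at each of $M$ distant contacts. The expected number of outcomes is $\bbE[M;A\nlr X]$. An outcome is specified by the set $\Delta\subset\xi\cap W\cap\bbD(x_y,R)$ of points deleted without replacement, the points lowered, the sampled points used, their order in $\yy$, and $\tau$. Given $\Gamma$, different contacts produce tuples $\yy$ in disjoint discs, and the sampled points have a bounded joint density with respect to products of $\mu$. Summing over $\Gamma$ and then over $\tau$, we bound $\bbE[M;A\nlr X]$ by a bounded number of terms of the form
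\[
C\,\bbE\sum_{\text{lowered points}}\int\prod_{\text{sampled }y_i}\mu(dy_i)\sum_\Delta F(\xi',\yy),
\]
with all modified points in $W$. By the Mecke formula, the sum over a point $v$ to be lowered becomes an integral with respect to $\mu(dv)=40^{1+\alpha}\mu(d\hat v)$. By \eqref{delete}, the sum over $\Delta$ costs a constant factor. Each term is therefore at most
\[
C\int_{W^k}\mu^{\otimes k}(d\yy)\,\bbE F(\xi\cup\yy,\yy)\le C\,\bbE\sum_{\yy\subset\xi}F(\xi,\yy),
\]
and \eqref{recover} concludes the proof.
\end{proof}

Let now $\cF$ be the event that $D$ contains a path starting in $X$ and belonging to a prescribed measurable family. For a possible value $\tau$ of $\Gamma$, let $O_\tau$ be the closed $8r_c$-neighborhood of the vertices of $\tau$ in $Z$. Let $\cF_\tau$ be the event that $\cF$ is realized by a path with no vertex in $O_\tau$. We put
\[
u:=\bbP(A\text{ is joined to }B\text{ in }V),\qquad p:=\bbP(A\lr X),\qquad q:=\sup_\tau\bbP(\cF_\tau).
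\]

\begin{Lemma}\label{glue2}
It holds $u\,\bbP(\cF)\le Cp+q$ and $\max\{p,q\}\succeq\min\{u,\bbP(\cF)\}$.
\end{Lemma}

\begin{proof}
On the event that $\Gamma$ exists and $A\nlr X$, condition on the clusters of $D$ meeting $A$ and on $\Gamma=\tau$. The remaining random points form a Poisson process on a subset, and paths from $X$ use only remaining points. Hence $\cF_\tau$ has conditional probability at most $q$. Since $\cF\cap\{M=0\}\subset\cF_\tau$, Harris' inequality and Lemma \ref{glue1} give $u\,\bbP(\cF)\le p+Cp+q$.

Under the same conditioning, let $K_0$ and $M_0\le M$ be the analogues of $K$ and $M$ after removing the remaining points in $O_\tau$. The events $\{M_0\le j\}$ and $\cF_\tau^c$ are decreasing, so their intersection has at least $1-q$ times the probability of the first. If $M_0\le j$, the part of $O_\tau$ within $2r_c$ of $K_0$ is covered by $j$ discs of radius $2R$. Given the points outside $O_\tau$, this part contains no remaining point with probability at least $e^{-Cj}$. In that case $K=K_0$, and $\cF_\tau^c$ implies $\cF^c$. Averaging, and applying Lemma \ref{glue1} to $\{M>j\}$, we get
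\[
1-p\le(1-u)+\frac Cj+e^{Cj}\,\frac{1-\bbP(\cF)}{1-q}\qquad\text{for all }j\ge1 .
\]
Thus $\max\{p,q\}\to1$ as $\min\{u,\bbP(\cF)\}\to1$.
\end{proof}

We say that a path \emph{traverses} a rectangle if it has an arc in the rectangle which joins the two long boundary segments and stays at distance more than $2R$ from the short ones. Given $X$ and a set $D_0$, a \emph{pipe} is a sequence of rectangles $V_1,\dots,V_J$, each with a marked short side $A_j$, such that $V_j^+\subset W\setminus X$ and the following holds. For $j<J$, every path from $X$ to $A_j$ in $D_j:=D_0\cup V_1^+\cup\dots\cup V_j^+$ traverses $V_{j+1}$. One builds a pipe along a simple polygonal line leaving $D_0$ by laying $V_{j+1}$ across a part of $V_j$ which sticks out of $D_{j-1}$.

\begin{Corollary}\label{pipe}
Suppose that each $V_j$ is crossed lengthwise with probability at least $u$. Let $p_0$ be the probability that a path in $D_0$ from $X$ traverses $V_1$, and $p_J$ the probability that $X$ is joined to $A_J$ in $D_J$. Then $p_J\ge(cu)^Jp_0$, and $p_J\succeq\min\{u,p_0\}$ with a function $h$ depending only on $J$.
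\end{Corollary}

\begin{proof}
Apply Lemma \ref{glue2} to $V=V_1,\dots,V_J$ in turn, with $Z$ the part of $V$ at distance at least $3R/2$ from its short boundary segments. A traversing path intersects every lengthwise crossing in the plane, so $q=0$.
\end{proof}

\section{Crossing probabilities}\label{sec_cross}

\begin{Proposition}\label{rsw}
For each $K\ge1$ it holds $f_r(Kn,n/K)\succeq\phi_r(n)$ for $n\ge n_0$.
\end{Proposition}

\begin{proof}
For bounded $n$ both sides are bounded away from $0$ and $1$, so we take $n$ large. We omit $r$. Below $k$ is a small fixed multiple of $n$, depending on $K$.

\emph{Step 1: $f(k,1.01k)\succeq\phi(n)$.} Stop a crossing of $\bbA(n,2n)$ when its diameter first exceeds $1.005k$. Its width orthogonal to a diameter is at most the diameter. Hence it crosses the short way, with margins $0.002k$, a rotated copy of $[0,k]\times[0,1.01k]$. So it crosses a member of a fixed family of boundedly many such copies. The square-root trick and isotropy give the claim.

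\emph{Step 2: a slightly elongated rectangle.} Taking $k$ as unit of length, we show that
\begin{equation}\label{elong}
\max\{f(1.2,1.17),\,f(1.15,1.11),\,f(1.9,1.18)\}\succeq\phi(n).
\end{equation}
Let $V=[-1,0]\times[0,1.01]$, with left side $A$ and right side $B$. Let $H=[-0.95,0.2]\times[-0.06,1.11]$, with right side $X$, and let $\cF$ be the event that $H$ is crossed horizontally. Take $Z=V\cap\{x_1\ge-0.96\}$ and $D=[-1,0.2]\times[-0.06,1.11]$. By Step 1, at the scales $k$ and $1.15k$, and by Lemma \ref{glue2}, we have $\max\{f(1.2,1.17),q\}\succeq\phi(n)$. It remains to show that the left-hand side of \eqref{elong} is $\succeq\bbP(\cF_\tau)$, uniformly in $\tau$.

Prolong $\tau$ horizontally to the axis $\{x_1=0\}$. Extract a simple arc $\tau_0$ from $\{x_1=-0.95\}$ to the axis, with interior strictly between these lines, and let $\tau_1$ be its mirror image in the axis. The arc $\tau_0\cup\tau_1$ splits $[-0.95,0.95]\times[-0.06,1.11]$ into two Jordan domains $Q_\pm$.

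On $\cF_\tau$ there is a crossing of $H$ whose vertices are at distance more than $6r_c$ from $\tau_0$. If they are also at distance more than $2r_c$ from $\tau_1$, it stays in $Q_+$ or in $Q_-$, and so it crosses one of two fixed rectangles of length $1.15$ and height at most $1.11$. Otherwise, following it from the left, we find that one of the events $\cE_\pm$ below occurs. Here $\cE_\pm$ is the event that a path in
\[
V_\pm:=\{x\in H\cap Q_\pm:\ {\rm dist}(x,\tau_0)>6r_c,\ {\rm dist}(x,\tau_1)>2r_c\}
\]
joins the left side of $H$ to the $4r_c$-neighborhood of $\tau_1$.

By the square-root trick it suffices to show that $f(1.9,1.18)\succeq\bbP(\cE_\pm)$. Adding two segments of length at most $4r_c$ turns a path realizing $\cE_\pm$ into a curve in $\overline{Q_\pm}$ from the left boundary to $\tau_1$. The mirror event gives a curve from the right boundary to $\tau_0$. Any two such curves intersect, so the paths have vertices within $8r_c$ of each other. We apply Lemma \ref{glue2} with $V=V_\pm$, $A$ the left side of $H$, $X$ its mirror image, $\cF$ the mirror event and $Z=V_\pm\cap\{x_1\ge-0.21\}$. Here $q=0$, and \eqref{elong} follows.

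\emph{Step 3: if $a\ge1.01b$ and $b\ge n_0$, then $f(2a-1.001b,\,1.001b)\succeq f(a,b)$.} Let $t=0.0005b$ and
\[
H=[b/2+t-a,\,b/2+t]\times[0,b],\qquad V=[-b/2,b/2]\times[-t/2,b+t/2].
\]
By symmetry, with probability $\succeq f(a,b)$ a vertical crossing of $V$ ends in the right half of its top side. Every horizontal crossing of $H$ traverses $V$. By Lemma \ref{glue2}, with probability $\succeq f(a,b)$ the left side of $H$ is joined to that half side within the smallest rectangle $H'\supset H\cup V$. After short prolongations, such a path intersects every path realizing the mirror event. A second application of Lemma \ref{glue2} gives the claim: we take $V=H'$, $A$ its left side, $X$ the mirror image of $A$, and $Z=H'\cap\{|x_1|\le b/2+2t\}$.

Each use of Step 3 multiplies $a/b-1$ by at least $1.7$. Starting from \eqref{elong}, a bounded number of steps gives an aspect ratio at least $2K^2$. We choose $k$ so that the final height lies in $[n/(2K),n/K]$.
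\end{proof}

\begin{Proposition}\label{finite}
There is $\delta_0>0$ such that the following holds for $n\ge n_0$.
\begin{itemize}
\item[(i)] If $\phi_r(n)<\delta_0$, then a given disc of radius $n$ meets a path of diameter at least $tn$ with probability at most $Ce^{-ct}$. In particular $r\le r_c$.
\item[(ii)] If $\phi_r(n)>1-\delta_0$, then $r\ge r_c$. Moreover, with probability tending to one as $\ell\to\infty$, there are at least $c\ell/n$ paths in $[-2\ell,2\ell]\times[-\ell/4,\ell/4]$ from $\{x_1\le-\ell\}$ to $\{x_1\ge\ell\}$, such that each disc of radius $n$ meets at most $C$ of them.
\end{itemize}
\end{Proposition}

\begin{proof}
Item (i) is the Peierls bound for the finite-range dependent field of the events that $z+\bbA(n,2n)$ is crossed, $z\in n\mathbb Z^2$. We prove (ii) by dynamic renormalization.

\emph{Geometry.} Consider the sites $(i,j)\in\mathbb Z^2$ with $i+j$ even and the oriented bonds from $(i,j)$ to $(i+1,j\pm1)$, dilated by $n$. For a bond $e$, let $T_e$ be the square of side $n/10$ centered at the midpoint of $e$ and aligned with $e$. Cut it orthogonally to $e$ into equal slices $T_e^1,\dots,T_e^K$, numbered along $e$. Let $V_e^j$ be the middle third of $T_e^j$, prolonged symmetrically to a rectangle of size $n/5\times n/(30K)$.

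For each $j$ and each bond $e'$ leaving the head $z$ of $e$, fix a pipe as follows. It starts with $V_e^j$, runs alongside $T_e$ and on to $z$, and then follows $e'$ until the last third of $T_{e'}^K$. The number of its rectangles is bounded by an absolute constant, and they have width $n/(30K)$ and length at most $n$. We arrange that it stays away from all other squares, and that pipes with different $z$ stay apart outside the squares.

\emph{Constants.} Fix a small $\theta>0$. By Corollary \ref{pipe}, choose $\delta'>0$ such that for these pipes $\min\{u,p_0\}\ge1-\delta'$ implies $p_J\ge1-\theta$. Then choose $K$ with $(1-\delta')^K\le\theta$. Finally, by Proposition \ref{rsw}, choose $\delta_0$ so small that $\phi_r(n)>1-\delta_0$ forces $f_r(n,n/(30K))\ge1-\delta'$ and $n/K\ge n_0$.

\emph{Testing a site.} Each site is tested at most once, through one incoming bond, and then it receives a revealed \emph{region}. A tested site thus has a line of ancestors going back to a starting site. The source $X$ is the first side of the square on the bond entering that starting site. Let $\cE_e^j$ be the event that a path from $X$ traverses $V_e^j$, using only $T_e^1\cup\dots\cup T_e^j$ and the regions of the tail of $e$ and of its ancestors. We call $(e,j)$ \emph{ready} if exactly the slices before $T_e^j$ have been revealed and $\cE_e^j$ has conditional probability at least $1-\delta'$. For the bond entering a starting site, $(e,1)$ is ready.

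Suppose that $(e,j)$ is ready. The region of the head $z$ of $e$ is the union of $T_e^1,\dots,T_e^j$ and of the $R$-neighborhoods of the two pipes from $V_e^j$, with the two outgoing squares removed. To test $z$ we reveal this region. Then, for each outgoing bond $e'$, we reveal the slices of $T_{e'}$ in order until some $(e',j')$ is ready. We call $z$ \emph{good} if this happens for both bonds. Readiness is not affected by the tests of other sites.

Given the past, $\cE_{e'}^K$ has probability at least $1-\theta$. It implies each $\cE_{e'}^{j'}$, and the latter is decided once $T_{e'}^{j'}$ is revealed. Hence the probability that $\cE_{e'}^K$ occurs and no $(e',j')$ becomes ready is at most $(1-\delta')^K\le\theta$. So $z$ is good with conditional probability at least $1-4\theta$. Discarding some good sites at random, we may read the outcomes of the tests from an i.i.d.\ field of parameter $1-4\theta$. If $z$ is good, a path from $X$ comes within $2r_c$ of an outgoing square, inside the regions of $z$ and of its ancestors.

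\emph{Conclusion.} For small $\theta$, a search from one site finds infinitely many good sites with positive probability. Hence $r\ge r_c$.

Next take a box of sites with dimensions of order $\ell/n$, slightly longer than $[-\ell,\ell]$ and well inside the rectangle of the statement. By the contour argument for oriented percolation \cite{Du}, the probability of having no good oriented left-right crossing is exponentially small in $\ell/n$, even at the parameter $1-8\theta$. By \cite[Theorem 2.45]{G} and Menger's theorem, with probability tending to one there are $c\ell/n$ disjoint ones.

Run depth-first searches from the sites of the first column, from bottom to top. Try the lower bond first, skip tested sites, and stop each search when it finds a good site in the last column. Fix a family of disjoint good crossings. By induction on $k$, the sites tested up to the $k$-th success lie on or below its $k$-th lowest member. Indeed, to pass above this member the search must first have exhausted one of its sites, hence all later ones, and this is a success. So the searches find at least $c\ell/n$ disjoint crossings. The corresponding paths use the regions of disjoint sets of sites, and a disc of radius $n$ meets boundedly many regions.
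\end{proof}

Since $\phi_r(n)$ is continuous in $r$, Proposition \ref{finite} gives
\begin{equation}\label{atcrit}
\delta_0\le\phi_{r_c}(n)\le1-\delta_0\qquad\text{for all }n\ge n_0 .
\end{equation}
Let $h_0$ be the function of Proposition \ref{rsw} for $K=9$, so that $\bbA(n,8n)$ is crossed with probability at least $h_0(\phi_r(n))$. We fix $\delta\in(0,\delta_0)$ in \eqref{defL} such that
\begin{equation}\label{delta}
\delta\le h_0(\delta_0)/2,\qquad h_0(1-\delta)>1-\delta_0/2,\qquad L(I_0)\ge2n_0 .
\end{equation}

\section{Two-cluster events}\label{sec_two}

In this section we fix a level $r$, we write $\pi=\pi_r$, and all scales are at most $L(\{r\})$. Let $\cB(U,t)$ be the decreasing event that no path in $U$ has diameter at least $t$. For $n\ge n_0$ and ${\rm diam}\,U\le Kn$ we have
\begin{equation}\label{box}
f_r(Kn,n/K)\ge c(K),\qquad \bbP\big(\cB(U,n/K)\big)\ge c(K).
\end{equation}
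The first bound is Proposition \ref{rsw}. For the second, cover $U$ by discs of radius $n/(10K)$ and apply Harris' inequality, or ask $U$ to be empty if this radius is below $n_0$. By the BK inequality, the maximal number of disjoint paths in $U$ of diameter at least $n/K$ has mean at most $C(K)$. By independence in disjoint annuli, there is $\kappa\in(0,1)$ such that
\begin{equation}\label{onearm}
\bbP\big(\bbA(m,n)\text{ is crossed}\big)\le C(m/n)^\kappa,\qquad n_0\le m\le n .
\end{equation}
Moreover
\begin{equation}\label{base}
\pi(m,n)\ge c(K)\qquad\text{if }n_0\le m\le n\le Km .
\end{equation}
To see this, ask for crossings within distance $m/4$ of the two horizontal half-axes, and independently for $\cB(U,m/2)$, where $U$ is the rest of the annulus.

\begin{Proposition}\label{qm}
There is $n_1\ge n_0$ with the following properties.
\begin{itemize}
\item[(i)] For $n_1\le m\le j\le n$ it holds $\pi(m,j)\,\pi(j,n)\le C\pi(m,n)$.
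\item[(ii)] Let $n\ge2n_1$, and add to $\xi$ two points $y,y'$ with $x_y=-x_{y'}$, $|E_y|,|E_{y'}|\le r_c/200$ and $\dd(y,y')=r$. With probability at least $c\,\pi(n_1,n)$, after removing the edge $\{y,y'\}$ they lie in distinct clusters of $\bbD(0,n)$, both coming within $2r_c$ of its boundary.
\end{itemize}
\end{Proposition}

\begin{proof}
Let $\eta\le\eta_0:=10^{-4}$, $k\ge4m$, $|z_1|=|z_2|=k$ and $|z_1-z_2|\ge1000\eta k$. We define $\cS(m,k;z_1,z_2,\eta)$ as the event that
\begin{itemize}
\item for $i=1,2$, a path in $\bbA(m,k)$ joins the inner side to $\bbD(z_i,\eta k)$;
\item no path in $\bbA(m,2k)$ joins $\bbD(z_1,100\eta k)$ to $\bbD(z_2,100\eta k)$.
\end{itemize}
We write $s(m,k)$ for its probability when $z_1=-z_2=(k,0)$ and $\eta=\eta_0$. For $n\ge4k$ we define $s'(k,n)$ in the same way, with arms in $\bbA(k,n)$ from the outer side and with disconnection in $\bbA(k/2,n)$. A value of $\eta$ will be fixed in Step 2. We then take $n_1:=100n_0/\eta$, so that $\eta k\ge n_0$ throughout.

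\emph{Step 1: separated arms can be extended.} Let $W_1,W_2$ be sets at distance at least $3\eta k$. Suppose that $W_i\supset\bbD(z_i,50\eta k)$ and that the points of $W_i$ within $3\eta k$ of $\bbA(m,k)$ lie in $\bbD(z_i,60\eta k)$. Put $W=W_1\cup W_2$, $F=\bbA(m,k)\setminus W$ and $U=\bbA(k,8k)\setminus W$. Consider the events
\begin{itemize}
\item[$\cE_i$:] a path in $(F\cup W_i)\cap\bbA(m,k)$ joins the inner side to $\bbD(z_i,\eta k)$;
\item[$\cD_0$:] no path in $\bbA(m,2k)\setminus W$ joins the two discs $\bbD(z_i,100\eta k)$;
\item[$\cD$:] no path in $F\cup U$ joins the $2r_c$-neighborhoods of $W_1$ and $W_2$.
\end{itemize}
Then $\cS\subset\cD_0\cap\cE_1\cap\cE_2$. On $\cD$ no path in $\bbA(m,8k)$ joins $W_1$ to $W_2$, whatever the configuration in $W$.

We have $\cD_0\cap\cB(U,\eta k)\subset\cD$. Indeed, on $\cB(U,\eta k)$ a path violating $\cD$ must visit $F$, and it stays within $2\eta k$ of $F$. Its ends then lie in the two discs, so it violates $\cD_0$. Write $\bbP_F$ for the law given $\xi\cap F$. By Harris' inequality and \eqref{box}, $\bbP_F(\cD)\ge c(\eta)\bbP_F(\cD_0)$.

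Consider the two rectangles of size $60\eta k\times\eta k$ centered at $(1-5\eta)z_i$ and making angles $\pm\pi/4$ with the radius. Both stick out of $\bbA(m,k)$, and they cut off $\bbD(z_i,\eta k)$ from the inner side. Hence a path realizing $\cE_i$ traverses one of them. Suppose that $W_i$ contains the $R$-neighborhoods of two pipes, with at most $C(\eta)$ rectangles of width $\eta k$, which start with these two rectangles and lead to a common target. By Corollary \ref{pipe} and \eqref{box}, for at least one of the pipes, the event $\cE_i'$ that the arm extends along it satisfies $\bbP_F(\cE'_i)\ge c(\eta)\bbP_F(\cE_i)$. As the configurations in $U,W_1,W_2$ are independent,
\[
\bbP(\cD\cap\cE_1'\cap\cE_2')\ge c(\eta)\,\bbP(\cS).
\]
Let the pipes run inside $\bbD(0,4k)$ to the discs $\bbD(\pm(4k,0),4\eta_0k)$, and let $W_i$ contain the concentric disc of radius $400\eta_0k$. We obtain
\begin{equation}\label{extend}
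s(m,4k)\ge c(\eta)\,\bbP\big(\cS(m,k;z_1,z_2,\eta)\big),\qquad s(m,4k)\ge c_0\,s(m,k),
\end{equation}
where $c_0:=c(\eta_0)$.

\emph{Step 2: arms are usually separated.} For each crossing cluster of $\bbA(k/2,k)$, call \emph{tip} its vertex farthest from the origin. Given $2\eta_1\le\eta_2\le1/4$, call a tip $v$ \emph{$(\eta_1,\eta_2)$-isolated} if every crossing of $x_v+\bbA(\eta_1k,\eta_2k)$ belongs to the cluster of $v$ in $\bbA(k/2,2k)$. A cluster of $\bbA(k/2,2k)$ determines the tips it contains, and the mean number of tips is bounded. By \eqref{others} and \eqref{onearm}, the mean number of tips that are not isolated is at most $C(\eta_1/\eta_2)^\kappa$. We fix $\eta\le10^{-8}$ so small that, with probability at least $1-c_0/2$, all tips are both $(\sqrt\eta,1/4)$-isolated and $(200\eta,\sqrt\eta/4)$-isolated.

Suppose that this happens and that two distinct clusters cross $\bbA(m,2k)$. Then there are tips $v_1,v_2$, joined to the inner side within $\bbA(m,k)$ and not joined to each other in $\bbA(m,2k)$. By the first isolation they are at distance at least $\sqrt\eta k$. Choose $z_i$ within $\eta k$ of $v_i$, in a fixed set of $C/\eta$ points of the circle of radius $k$. By the second isolation, a path joining the discs $\bbD(z_i,100\eta k)$ would be connected to both tips. Hence $\cS(m,k;z_1,z_2,\eta)$ occurs. Isolation is independent of $\xi\cap\bbA(m,k/2)$, so \eqref{extend} gives, for $k\ge4m$,
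\[
\pi(m,2k)\le C\,s(m,4k)+\frac{c_0}2\,\pi(m,k/2),
\qquad\text{hence}\qquad
\frac{\pi(m,2k)}{s(m,4k)}\le C+\frac12\,\frac{\pi(m,k/2)}{s(m,k)} .
\]
For $m\le k\le4m$ we have $s(m,4k)\ge c$, by the construction used for \eqref{base}. Iterating, we get the first of the bounds
\begin{equation}\label{separ}
\pi(m,2k)\le C\,s(m,4k)\quad(k\ge m),\qquad \pi(k/2,n)\le C\,s'(k/4,n)\quad(2n_1\le k\le n).
\end{equation}
The second has the same proof with inside and outside exchanged. The tips are then the innermost vertices of the crossing clusters of $\bbA(k,2k)$, and the first rectangles are centered at $(1+5\eta)z_i$.

\emph{Step 3: proof of (i).} Let $4m\le k\le n/32$. The events defining $s(m,k)$ and $s'(8k,n)$ are independent. We apply Step 1 to both at once. Let $W_1=-W_2$ be the union of the $50\eta_0k$-neighborhood of $[k,8k]\times\{0\}$ and $\bbD((8k,0),400\eta_0k)$. Put $F=(\bbA(m,k)\cup\bbA(8k,n))\setminus W$ and $U=\bbA(k,8k)\setminus W$. The two events $\cD_0$, together with $\cB(U,\eta_0k)$, again imply $\cD$.

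In each $W_i$ extend the inner and the outer arm along pipes whose last rectangles form a cross. Apply the first bound of Lemma \ref{glue2} under $\bbP_F$. Here $V$ is the domain of the extended outer arm, $A$ and $X$ are the outer and inner sides of $\bbA(m,n)$, $Z$ is a neighborhood of the middle of the cross, and $q=0$. At the cost of a constant factor we get a crossing of $\bbA(m,n)$ in $F\cup W_i$. It necessarily visits $W_i$, so on $\cD$ the two crossings lie in distinct clusters. With \eqref{separ}, this gives
\[
\pi(m,n)\ge c\,s(m,k)\,s'(8k,n)\ge c\,\pi(m,k/2)\,\pi(16k,n).
\]
If $n\ge128m$, take for $k$ the point of $[4m,n/32]$ closest to $j$, and use \eqref{base} and the monotonicity of $\pi$. If $n<128m$, use \eqref{base} alone.

\emph{Step 4: proof of (ii).} By isotropy we may take $x_y=(t,0)$ with $0.49r\le t\le0.5r$. Let $k=n_1/2$, so that $s'(k,n)\ge c\,\pi(n_1,n)$. We use the inward version of Step 1 with
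\[
W_1=-W_2=\bbD((k,0),50\eta_0k)\cup\big([0.8r,k]\times[-50\eta_0k,50\eta_0k]\big).
\]
In place of $\cB(U,\eta_0k)$ we ask the bounded set $U=\bbD(0,k)\setminus W$ to contain no point of $\xi$. The only edge between $W_1\cup\{y\}$ and $W_2\cup\{y'\}$ is $\{y,y'\}$, and on $\cD_0$ these sets are not joined through $F$.

Extend the arm in $W_1$ so that it traverses $V=[0.8r,k/2]\times[-\eta_0k,\eta_0k]$. Since $V$ has bounded size, $y$ is joined to its right side within $V\cup\{x_y\}$ with probability at least $c$. Lemma \ref{glue2} with $A=\{x_y\}$ then attaches the arm to $y$ at constant cost. We do the same in $W_2$.
\end{proof}

\begin{Proposition}\label{growth}
For $n_1\le m\le n$ it holds $\pi(m,n)\ge c(m/n)^{2-\kappa}$.
\end{Proposition}

\begin{proof}
We use the two-function inequality of \cite[Section 3]{OSSS}. On a product of finitely many probability spaces, let the $\{0,1\}$-valued function $\varphi$ be computed by a randomized algorithm which reads coordinate $i$ with probability $\delta_i$. Then, for bounded $\psi$,
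\[
{\rm Cov}(\varphi,\psi)\le\sum_i\delta_i\,\bbE|\psi-\psi^{(i)}|,
\]
where $\psi^{(i)}$ is the value of $\psi$ after resampling coordinate $i$. The proof there does not use finiteness of the factors.

By \eqref{base} we may assume $n\ge100m$. Let $Q=[-3n,3n]^2$ and $Q'=[-n,n]^2$. Let $\varphi$ indicate a horizontal crossing of $Q$, and let $\psi:=\bbE[\varphi\,|\,\xi\cap Q']$. Put $H=[-3n,3n]\times[-n/2,n/2]$, $\cB_1=\cB(Q\setminus H,n/10)$ and $\cB_2=\cB(Q',n/10)$. On $\cB_1\cap\cB_2$ we have $\varphi=0$. Condition on the points outside $H$. The conditional mean of $\varphi$ is at least $c$ by \eqref{box}. By Harris' inequality, both the conditional covariance of $\varphi$ and $\mathbf 1_{\cB_2}$ and the covariance of their conditional means are nonpositive. Keeping only the contribution of $\cB_1$, we get
\[
-{\rm Cov}(\psi,\mathbf 1_{\cB_2})=-{\rm Cov}(\varphi,\mathbf 1_{\cB_2})\ge c\,\bbP(\cB_1\cap\cB_2)\ge c .
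\]
Hence ${\rm Cov}(\varphi,\psi)={\rm Var}(\psi)\ge c$.

Divide $Q$ into square blocks of side between $m/8$ and $m/4$, so that $Q'$ is a union of blocks. Choose $t$ uniformly in $[-n,n]$, and explore block by block the clusters of $Q$ coming within $2r_c$ of $\{x_1=t\}$. This computes $\varphi$, and $\delta_i\le C(m/n)^\kappa$ by \eqref{onearm}. Blocks outside $Q'$ do not affect $\psi$. If resampling a block in $Q'$ changes $\varphi$, then, with that block emptied, its $2r_c$-neighborhood is joined to the two sides of $Q$ by distinct clusters. Thus $\bbE|\psi-\psi^{(i)}|\le\bbE|\varphi-\varphi^{(i)}|\le\pi(m,n)$. We conclude that $c\le C(m/n)^\kappa(n/m)^2\pi(m,n)$.
\end{proof}

By Propositions \ref{qm} and \ref{growth}, changing the radii by bounded factors changes $\pi$ by a bounded factor, and
\begin{equation}\label{poly}
m^2\pi(n_1,m)\le C(m/n)^\kappa\,n^2\pi(n_1,n),\qquad n_0\le m\le n .
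\end{equation}

\section{Near-critical stability and proof of Theorem \ref{teo2}}\label{sec_near}

\begin{Lemma}\label{merge}
Let $I\subset I_0$ be a closed interval of positive length. Then $L(I)\le C|I|^{-1/\kappa}$, and there is $t\in I$ such that $|I|\,L(I)^2\,\pi_t(n_1,L(I))\le C$.
\end{Lemma}

\begin{proof}
We show that $N^2\int_I\pi_t(n_1,N)\,dt\le C$ for every finite $N\le L(I)$. Together with Proposition \ref{growth}, this gives both claims. We may assume $N\ge5n_1$, and we put $n=N/5$.

Add the edges in $\bbD(0,3n)$ in the order of their labels, up to the level $\max I$. Call a cluster large if its diameter is at least $n$. The number of edges that merge two large clusters is at most the number of minimal large clusters formed during the process. These are disjoint, so their mean number is at most $C$.

On the other hand, consider the pairs with midpoint in $\bbD(0,n)$, energies in $[-r_c/200,r_c/200]$ and label in $dt$. Their mean number is at least $cn^2dt$. By Proposition \ref{qm}-(ii), such a pair merges two large clusters with probability at least $c\,\pi_t(n_1,N)$. The Mecke formula concludes the proof.
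\end{proof}

\begin{Definition}
For $J=[s,s']\subset I_0$, let $\cA_J(m,n)$ be the event that some graph $H$ with $G_s\subset H\subset G_{s'}$, restricted to $\bbA(m,n)$, has two distinct crossing clusters. The event is sure if $n<2m$. We write $a_J(m,n)$ for its probability.
\end{Definition}

Equivalently, there are two disjoint crossings in $G_{s'}$ which are not joined by a path of $G_s$ in the annulus. The event grows when $J$ grows or the annulus shrinks.

\begin{Lemma}\label{stable}
There is $\theta_0>0$ with the following property. Let $r_c,t\in J$ and $2n_1\le N\le L(\{t\})$. If $\theta:=|J|N^2\pi_t(n_1,N)\le\theta_0$, then $a_J(n_1,N)\le C\pi_t(n_1,N)$ and $L(J)\ge N$.
\end{Lemma}

\begin{proof}
Let $n_1\le m$ and $16m<n\le N$. On $\cA_J(m,n)$, choose a witness $H$ which differs from $G_t$ in as few edges as possible. If they agree on $\bbA(2m,n/2)$, then two $G_t$-clusters cross this annulus. Otherwise it contains an edge $e$ with label in $J$ whose switching destroys the two-cluster property. Either $e\notin H$ joins two crossing clusters, or $e\in H$ is a bridge between a part touching the inner side and a part touching the outer side. In both cases the ends of $e$ lie in distinct clusters of $H\setminus\{e\}$, each reaching a side of $\bbA(m,n)$.

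Let an end $x$ of $e$ lie in $\bbA(j,2j)$, where $j\in\{2m,4m,\dots\}$ and $j\le n/2$. Then $\cA_J(n_1,j/4)$ occurs around $x$, and $\cA_J(m,j/2)$ and $\cA_J(4j,n)$ occur as well. These three events and $e$ involve disjoint regions. By the Mecke formula,
\[
a_J(m,n)\le\pi_t(2m,n/2)+C|J|\sum_jj^2\,a_J(n_1,j/4)\,a_J(m,j/2)\,a_J(4j,n).
\]
We prove $a_J(m,n)\le K\pi_t(m,n)$, for a suitable constant $K$, by induction on the integer part of $n-m$. For $n\le16m$ this is \eqref{base}. For $n>16m$, the induction hypothesis, Proposition \ref{qm}-(i) and \eqref{poly} bound the right-hand side above by $(C+CK^3\theta)\pi_t(m,n)$. It suffices to take $K$ large and then $\theta_0$ small.

Let now $J=[s,s']$ and $n_0\le n\le N$. Suppose that $G_{s'}$ crosses $\bbA(n,8n)$ while $G_s$ does not cross $\bbA(2n,4n)$. Take a minimal graph between $G_s$ and $G_{s'}$ which crosses $\bbA(n,8n)$. It has an edge in $\bbA(2n,4n)$ outside $G_s$. This edge is a bridge as above, so $\cA_J(n_1,n/2)$ occurs around it. The probability of this is at most $C|J|n^2a_J(n_1,n/2)\le C\theta$. Hence
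\[
h_0(\phi_{s'}(n))\le\phi_s(2n)+C\theta .
\]
By \eqref{atcrit} we have $\phi_{s'}(n)\ge\delta_0$ and $\phi_s(2n)\le1-\delta_0$. For small $\theta_0$, \eqref{delta} then gives $\phi_s(2n)\ge\delta$ and $\phi_{s'}(n)\le1-\delta$. As $L(J)\ge2n_0$, it follows that $L(J)\ge N$.
\end{proof}

\begin{Proposition}\label{key}
Let $r_c\in I\subset J\subset I_0$ be closed intervals with $|J|=k|I|>0$. Then
\[
L(J)\ge c\,k^{-1/\kappa}L(I),\qquad |I|\,L(I)^2\,a_J(n_1,L(I))\le Ck^{2/\kappa}.
\]
\end{Proposition}

\begin{proof}
Let $N=c_1k^{-1/\kappa}L(I)$ with $c_1$ small. If $N<2n_1$, then $L(I)\le Ck^{1/\kappa}$ and both bounds are trivial. Otherwise take $t$ from Lemma \ref{merge}. By \eqref{poly}, $|J|N^2\pi_t(n_1,N)\le Cc_1^\kappa\le\theta_0$. Lemma \ref{stable} gives $L(J)\ge N$ and $a_J(n_1,L(I))\le a_J(n_1,N)\le C/(|J|N^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo2}]
By \eqref{atcrit}, $L(\{r_c\})=\infty$. As $L(\cdot)$ is nonincreasing, the first bound of Proposition \ref{key} shows that $L_\pm(\e)$ and $L_\pm(\e/2)$ are all comparable to $L([r_c-\e,r_c+\e])$. Let $J$ be one of the two intervals defining $L_\pm(\e)$. The second bound, with $I=J$, gives $\e L(J)^2\pi_{r_c}(n_1,L(J))\le C$. Finally take $t=r_c$ and $N=L(J)+2n_1$ in Lemma \ref{stable}. Its conclusion $L(J)\ge N$ fails, so $\e N^2\pi_{r_c}(n_1,N)>\theta_0$. This gives the reverse inequality.
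\end{proof}

\section{Proof of Theorem \ref{teo1}}\label{sec_proof}

We use the units of Section \ref{sec_main}, so that conductances are $e^{-\zeta\dd(v,w)}$. Since $E_*\beta/\zeta\ge2r_c$, the energy cutoff removes no edge of $G_r$ for $r\in I_0$. We put
\[
s_k:=r_c+k/\zeta,\qquad J_k:=[s_{-k},s_k],\qquad k_*:=\lfloor r_c\zeta/2\rfloor,\qquad L:=L(J_1).
\]
By Theorem \ref{teo2}, $L_\pm(1/\zeta)\asymp L$. By \eqref{atcrit} and \eqref{defL}, there are scales $n_\pm\asymp L$ with $\phi_{s_{-1}}(n_-)<\delta_0$ and $\phi_{s_1}(n_+)>1-\delta_0$. So both parts of Proposition \ref{finite} apply \emph{at the same scale} $L$: Item (i) to $G_{s_{-1}}$ and Item (ii) to $G_{s_1}$.

\subsection{Relevant filaments}
Let $\rho(x)$ be the supremum of $2$ and of those $t\ge2$ for which $G_{s_{-1}}$ crosses $x+\bbA(tL,2tL)$. It depends only on the points at distance at least $2L$ from $x$, and $\bbE\rho(x)^4\le C$ by Proposition \ref{finite}-(i). A $G_{s_{-1}}$-cluster meeting $\bbD(x,tL)$ lies in $\bbD(x,2(t+\rho(x))L)$. Moreover, with probability tending to one as $\ell\to\infty$,
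\begin{equation}\label{small}
\text{all $G_{s_{-1}}$-clusters meeting $[-2\ell,2\ell]^2$ have diameter at most }\ell/8 .
\end{equation}

The \emph{rank} of an ordered pair $(v,w)$ is $k:=\lfloor\zeta|\dd(v,w)-r_c|\rfloor+1$. We call the pair \emph{relevant} if $k>k_*$, or if $k\le k_*$ and $\cA_{J_k}(n_1,L)$ occurs around $x_v$. Let $Y_k$ be the sum of $\rho(x_v)^4$ over the relevant pairs of rank $k$ with $v\in\Lambda_\ell$.

\begin{Lemma}\label{count}
It holds $\bbE Y_k\le Ck^C(\ell/L)^2$ for all $k\ge1$.
\end{Lemma}

\begin{proof}
Let $k\le k_*$. Pairs of rank $k$ have density at most $C/\zeta$. The pair, the event $\cA_{J_k}(n_1,L)$ and $\rho$ involve disjoint regions. Hence $\bbE Y_k\le C\ell^2\zeta^{-1}a_{J_k}(n_1,L)$, and we apply Proposition \ref{key} with $I=J_1$ and $J=J_k$.

Let $k>k_*$. Then $L\le C\zeta^{1/\kappa}\le Ck^{1/\kappa}$ by Lemma \ref{merge}. Pairs of rank $k$ have label at most $Ck$, hence density at most $Ck^C$. Adding such a pair to $\xi$ raises $\rho(x_v)$ by at most $Ck$. The Mecke formula gives the claim.
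\end{proof}

\subsection{Lower bound}
Suppose that \eqref{small} holds and that $G_{s_1}$ contains $N\ge c\ell/L$ paths as in Proposition \ref{finite}-(ii). For each of them, consider the graph formed by the path and by all $G_{s_{-1}}$-clusters that it meets. Take the minimal spanning tree of this graph with respect to the labels, and the tree path between the two ends of the original path. By \eqref{small}, the tree path contains a subpath which crosses $\Lambda_\ell$ from left to right in the network defining $\sigma_\ell$.

Let $\{v,w\}$ be an edge of this subpath with $v\in\Lambda_\ell$, and let $k$ be its rank. We claim that $(v,w)$ is relevant when $\ell$ is large. We may assume $k\le k_*$. The two halves of the tree path are disjoint paths of $G_{s_1}$ which leave $\bbD(x_v,L)$. A path of $G_{s_{-k}}$ joining them would belong to our graph, and all its labels would be smaller than $\dd(v,w)$. This contradicts the minimality of the tree, and the claim follows. Since a.s.\ $\dd(v,w)<s_1$, the resistance of the edge is at most $e^{r_c\zeta+2-k}$.

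Send a current $1/N$ along each of the $N$ subpaths. A subpath can use $v$ only if the original path meets the $G_{s_{-1}}$-cluster of $v$, and this holds for at most $C\rho(x_v)^2$ of them. By Thomson's principle,
\[
\sigma_\ell^{-1}\le C\,e^{r_c\zeta}\,(L/\ell)^2\sum_{k\ge1}e^{-k}\,Y_k .
\]
By Lemma \ref{count} the right-hand side has mean at most $Ce^{r_c\zeta}$. Thus $\sigma_\ell\ge ce^{-r_c\zeta}$ with probability at least $1/2$ for large $\ell$. As the limit is nonrandom, $\sigma(\beta)\ge ce^{-r_c\zeta}$.

\subsection{Upper bound}
We partition the nodes in $Q=[-\ell,\ell]^2$ into \emph{cells}, working with the graphs induced on $Q$. Each cell grows from a \emph{seed}. At stage $0$, every $G_{s_{-1}}$-cluster of diameter at least $3L$ becomes a seed, and the other $G_{s_{-1}}$-clusters are called \emph{free}. Stage $k$, for $1\le k\le k_*$, has two parts.
\begin{itemize}
\item[(a)] As long as some $G_{s_k}$-connected union of free clusters has diameter at least $3L$, choose a minimal one and make it a new seed. Its diameter is at most $7L$, and its clusters are no longer free.
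\item[(b)] The $G_{s_k}$-components of the remaining free nodes have diameter less than $3L$. Each component that is $G_{s_k}$-adjacent to some cell is added to one such cell. The others are entire $G_{s_k}$-clusters, and they are the free clusters of the next stage.
\end{itemize}
After stage $k$, every cell is a $G_{s_k}$-connected union of $G_{s_{-1}}$-clusters. It has diameter at least $3L$, and it lies within distance $4kL$ of its seed. The clusters still free after stage $k_*$ become cells, each being its own seed. On each cell let $u$ be the first coordinate of a chosen point of its seed. Outside $Q$ let $u$ be the first coordinate of the node.

Let $\ell$ be large, let $v\in\Lambda_\ell$ and $u(v)\ne u(w)$, and let $k$ be the rank of $(v,w)$. Then $\dd(v,w)>s_{-1}$, so the conductance is at most $e^{-r_c\zeta+2-k}$. We claim that
\begin{equation}\label{jump}
(v,w)\text{ is relevant and }|u(v)-u(w)|\le CL\,(k+\rho(x_v)).
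\end{equation}
Suppose that $k\le k_*$, so that $\{v,w\}$ is an edge of $G_{s_k}$. If one end were free after stage $k$, both would lie in the same free cluster, and they would end up in the same cell. Hence after stage $k$ they lie in two different cells. Each of these cells contains a path of $G_{s_k}$ from $v$ or $w$ leaving $\bbD(x_v,L)$, and no path of $G_{s_{-1}}$ in $Q$ joins the two cells. So the pair is relevant. For every $k$, the seeds concerned are within distance $CkL$ of $v$. Each is a $G_{s_{-1}}$-cluster or has diameter at most $7L$. This proves \eqref{jump}.

Let $\psi$ be the piecewise linear function equal to $0$ on $(-\infty,-1/4]$ and to $1$ on $[1/4,\infty)$. If \eqref{small} holds and $\ell$ is large, then $u$ differs from the first coordinate by at most $\ell/4$. Hence $\psi(u/\ell)$ is an admissible potential, and \eqref{jump} gives
\[
\sigma_\ell\le C\,e^{-r_c\zeta}\,(L/\ell)^2\sum_{k\ge1}k^2e^{-k}\,Y_k .
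\]
By Lemma \ref{count} the right-hand side has mean at most $Ce^{-r_c\zeta}$. As before, we conclude that $\sigma(\beta)\le Ce^{-r_c\zeta}$. This completes the proof of Theorem \ref{teo1}.\qed

\end{document}
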